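\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\sub}{\subseteq}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{A Subpolynomial Upper Bound for Separating Words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any two distinct binary words of length $n$ are separated by a deterministic finite automaton with $\exp(O((\log n)^{3/4}(\log\log n)^{1/4}))$ states. In particular, $n^{o(1)}$ states suffice. The best previous bound, due to Bathie, was $O(n^{1/4}\log^8 n)$.
\end{abstract}

\maketitle

\section{Introduction}

A deterministic finite automaton (DFA) \emph{separates} two words if it accepts one and rejects the other. Let $f(n)$ be the least $m$ such that every two distinct words in $\{0,1\}^n$ are separated by a DFA with at most $m$ states. Goral\v{c}\'ik and Koubek \cite{GK} showed that $f(n)$ is $\Omega(\log n)$ and $o(n)$. Robson \cite{Robson} lowered the upper bound to $O(n^{2/5}\log^{3/5}n)$, and Chase \cite{Chase} to $O(n^{1/3}\log^7n)$. The power of the logarithm in Chase's bound was reduced to $7/3$ by Xu \cite{Xu} and to $2$ by Kazana \cite{Kazana}. Very recently, Bathie \cite{Bathie} obtained $f(n)=O(n^{1/4}\log^8n)$.

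Here we show that $f(n)$ grows more slowly than every positive power of $n$.

\begin{theorem}\label{main}
Any two distinct words in $\{0,1\}^n$ are separated by a DFA with
$$\exp\Big(O\big((\log n)^{3/4}(\log\log n)^{1/4}\big)\Big)$$
states.
\end{theorem}

The proof is combinatorial. The only outside results it uses are the periodicity theorem of Fine and Wilf and Chebyshev's estimates for primes.

\section{Definitions and Notation}

Logarithms are to base $2$, and $n$ is assumed large. We fix
$$L=\Big\lceil\Big(\frac{\log n}{\log\log n}\Big)^{1/4}\Big\rceil,\qquad g=\lceil(3n)^{1/L}\rceil,\qquad R=\lceil\log^4n\rceil,$$
and $G=g^3$, $H=g^9$, $K=g^{10}$. A quantity is \emph{modest} if it is at most $(\log n)^{O(L^2)}$. Since $\log g$ has order $L^3\log\log n$, modest quantities are $g^{o(1)}$.

The \emph{places} of a word $x$ are $0,1,\dots,|x|$. We write $x(a,b]=x_{a+1}\cdots x_b$, and $x(I)=x(a,b]$ if $I=[a,b]$. A \emph{factor} is a contiguous subword. A nonempty word $u$ is \emph{primitive} if it is not a power of a shorter word, and $u^\infty$ is its two-sided infinite repetition. The theorem of Fine and Wilf \cite{FW} says that a word of length at least $\pi+\pi'$ with periods $\pi$ and $\pi'$ has period $\gcd(\pi,\pi')$. Hence, if $u$ is primitive of length $\pi$, then
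\begin{equation}\label{fw}
\text{a factor of $u^\infty$ with a period less than $\pi$ has length less than $2\pi$.}
\end{equation}
A \emph{run} of period $\pi$ is a factor with least period $\pi$ and length at least $2\pi$ that cannot be extended with this period. Distinct runs of periods $\pi,\pi'$ share fewer than $\pi+\pi'$ letters.

A \emph{$K$-power} is a word $u^K$ with nonempty \emph{root} $u$. A word has a \emph{plain end} if it does not end with a $K$-power, and a \emph{plain start} if it does not begin with one. Let $\rho_w(t)$ be the least root length of a $K$-power ending at the place $t$ of $w$, or $\infty$ if there is none. A shortest root is primitive. We call $t$ a \emph{$\pi$-stop} if $\rho_w(t)\ge\pi$, and a \emph{$\pi$-start} if no $K$-power with root shorter than $\pi$ begins at $t$.

A \emph{description} of a word is a factorization into pieces. Each piece is either a letter, of cost $1$, or a factor of $v^\infty$ for a nonempty word $v$ that comes with its own description; such a piece costs $K$ times as much as that description. The cost of a description is the sum of the costs of its pieces, and the \emph{norm} $\|w\|$ is the least cost of a description of $w$. The norm is subadditive, is at most the length, and does not increase on passing to a factor.

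A \emph{machine} is a DFA without a choice of accepting states. Its state after reading $x(0,t]$ is $s_x(t)$, and we say that $x$ \emph{visits} this state at $t$. For a prime $p$, a \emph{$p$-machine} is one whose state determines $t \bmod p$ and the last letter read. A \emph{refinement} of $M$ is a machine whose state determines that of $M$. It is \emph{modest} if the number of states grows by a modest factor. We identify a state of $M$ with its set of preimages in any refinement.

Given modestly many nonzero integers of absolute value at most $2n$, some modest prime $q$ divides none of them. So suppose we list modestly many unwanted visits in words of length at most $2n$, each to a state $s_x(z)$ at a place other than $z$. Adjoining a counter for $t\bmod q$ gives a modest refinement in which none of them is a visit to the new state $s_x(z)$. We call this \emph{filtering}.

\section{Reusing one counter, and an outline of the proof}

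This section is informal. The automaton of \cite{Chase} stores the position modulo a prime $p$ and uses it twice: to match a word of length at most $p$, and to select occurrences of that word. We use a single counter modulo $p=g^{O(1)}$ on $L$ successive levels. Each level multiplies the number of states by a modest factor and the range of the machine by $g$.

Say that a machine recognizes a place within distance $D$ if its state there occurs nowhere else within that distance. Suppose we can arrange this for many places at once. The machine can then walk from one such place to the next and check a pattern consisting of a few letters at prescribed offsets.

To recognize a place $b$ within distance $gD$, start at $b$ with the empty pattern and move left until the current pattern has occurred about $H$ times. For most $p$ these occurrences are distinct modulo $p$, so the counter singles out any one of them. Unless the word is periodic there, many of them have a letter that disagrees with the majority of all occurrences. Adding such a letter to the pattern halves the number of occurrences, and we continue to the left with the new pattern. The result is a short chain of recognizable places leading to $b$. Halving by minority letters is the idea behind Vishkin's deterministic sampling \cite{Vishkin}; see also \cite[Lemma 16]{Bathie}.

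There are three difficulties. First, a small machine can check offsets only modulo small primes, in the manner of Karp and Rabin \cite{KR}. We repeat the check in $R$ consecutive stages with independent primes, so that every success contains true occurrences of the patterns. Bathie \cite[Lemma 6]{Bathie} uses separate primes for successive gaps to the same end. It is essential that the set of true occurrences does not depend on $p$. Second, we cannot afford the product of the automata for all our checks, so they must share memory. Third, no small machine can recognize a place deep inside a long run. This is why we measure distance by the norm, and why the two ends of a run need special treatment.

An induction over scales also drives the quasipolynomial bound for trace reconstruction of Burudgunte, Valiant and Wang \cite{BVW}. It suggested looking for such an induction here, though we use none of their results.

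\section{Proof of Theorem \ref{main}}

We deduce Theorem \ref{main} from a statement about four kinds of \emph{requests}. Each request concerns an interval $[a,b]$ of places in a word $x$.

\begin{itemize}
\item \textbf{Left.} Here $x(a,b]$ has a plain end. A machine \emph{meets} the request if $x$ does not visit $s_x(b)$ in $(a,b)$.
\item \textbf{Right.} Here $x(a,b]$ has a plain start. The request is met if $x$ does not visit $s_x(a)$ in $(a,b]$.
\item \textbf{Phase.} Here $x(a,b]$ has period $\pi=\rho_x(b)$ and length at least $K\pi$. We are also given an interval $I$ in a word $y$ such that $y(I)$ is a concatenation of at most $L+1$ words, each with a period less than $\pi$. The request is met if $x$ visits $s_x(b)$ in $[a,b]$ only at places congruent to $b$ modulo $\pi$, and $y$ does not visit $s_x(b)$ in $I\setminus\{b\}$.
\item \textbf{Split.} Here a word $y$ first differs from $x$ in letter $e$, where $a<e\le b$, and for $e\le t<b$ neither $x(a,t]$ nor $y(a,t]$ has a plain end. The request is met if $s_x(b)\ne s_y(b)$.
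\end{itemize}

The \emph{size} of a request is $\|x(a,b]\|$, or, for a Split request, the larger of this and $\|y(a,b]\|$. A request that is met by a machine is met by all its refinements. The following theorem is proved in Section 5.

\begin{theorem}\label{requests}
Any three requests in two words of length at most $3n/2$ are met by a single machine with $g^{O(1)}(\log n)^{O(L^3)}$ states.
\end{theorem}

We need two lemmas, both of which will be used again.

\begin{lemma}\label{ancestors}
Let $t$ be a place of a word $w$ with $|w|\le2n$. There are places $t=z_0>\dots>z_r$, with $r\le L$ and $\rho_w(z_r)=\infty$, such that the numbers $\pi_i=\rho_w(z_i)$, $i<r$, are finite and strictly increasing, and $w(z_{i+1}-(K-1)\pi_i,z_i]$ has period $\pi_i$ and length at least $K\pi_i$.
\end{lemma}

We call the $z_i$ the \emph{ancestors} of $t$ in $w$.

\begin{proof}
Suppose $\pi=\rho_w(z_i)$ is finite, and let $w(\sigma,z_i]$ be the longest factor of period $\pi$ ending at $z_i$. Choose $z_{i+1}\equiv z_i\pmod\pi$ with $(K-1)\pi\le z_{i+1}-\sigma<K\pi$, and put $\pi'=\rho_w(z_{i+1})$. If $\pi'<\pi$, the corresponding $K$-power is shorter than $2\pi$ by \eqref{fw}, so it also ends at $z_i$, which is impossible. The choice of $\sigma$ excludes $\pi'=\pi$. Thus $\pi'>\pi$. If $\pi'$ is finite, the theorem of Fine and Wilf gives $(K-1)\pi<\pi+\pi'$. The periods therefore grow by a factor of at least $K-2>g$, so $r\le L$.
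\end{proof}

Suppose $x$ and $y$ first differ in letter $e$, and let $a<e$. Let $b_x$ and $b_y$ be the first places $t\ge e$ at which $x(a,t]$ and $y(a,t]$, respectively, have plain ends. If both exist, we call $(x,y,a)$ a \emph{switch}. Its three requests are Left on $[a,b_x]$ in $x$, Left on $[a,b_y]$ in $y$, and Split on $[a,\min(b_x,b_y)]$.

\begin{lemma}\label{switch}
Suppose a machine meets the requests of a switch. After filtering, there are a set $E$ of states and a state $\omega\in E$ with the following property. The first visit of $x$ to $E$ after $a$ is in $[e,b_x]$ and is to $\omega$. The first visit of $y$ to $E$ after $a$ is in $[e,b_y]$ and is not to $\omega$.
\end{lemma}

\begin{proof}
Take $E=\{s_x(b_x),s_y(b_y)\}$ before filtering. By the Left requests, the two first visits lie in the stated intervals. Suppose they occur at the same place and in the same state, say $s_x(b_x)$. That place is then $b_x$, so $b_x\le b_y$, and the Split request is violated. Hence they differ in state or in place. After filtering they differ in state.
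\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\ne y$ have length $n$, and consider words $v$ of length $\lceil\log^2n\rceil$. Suppose no prefix of $xv$ longer than $x$ has a plain end. By Lemma \ref{ancestors}, $v$ then consists of at most $L$ pieces, each of which continues the preceding letters periodically. Each piece is determined by its length and period, so there are at most $(2n+1)^{2L}$ such $v$. The same holds for $y$. As $2(2n+1)^{2L}<2^{|v|}$, there is a $v$ for which $(xv,yv,0)$ is a switch.

Apply Theorem \ref{requests} to its requests, and then Lemma \ref{switch}. Redirect the transitions into $\omega$ to a new absorbing state, and the other transitions into $E$ to a second one. The resulting machine ends in different states on $xv$ and $yv$, and hence on $x$ and $y$. Finally, both $\log g$ and $L^3\log\log n$ are $O((\log n)^{3/4}(\log\log n)^{1/4})$.
\end{proof}

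\section{Proof of Theorem \ref{requests}}

We prove Theorem \ref{requests} by repeatedly reducing the size of the requests. The reduction introduces auxiliary words, which we need to keep under control.

A \emph{library} is a finite family of words, called \emph{texts}, each with an \emph{active interval} of places that ends at its last place. It has \emph{thickness} at most $N$ if every integer lies in at most $N$ active intervals and the texts have at most $N$ distinct prefixes of each length. For a request in a library, the words involved must be texts, and $[a,b]$ must lie in the active interval of $x$. For a Split request it must also lie in that of $y$.

\begin{theorem}\label{reduction}
Let $D\ge1$. Consider requests of size at most $gD$ in a library of thickness at most $N\le(\log n)^L$, whose texts have length at most $7n/4$. Suppose the total number $k$ of texts and requests is modest. Then there are an enlarged library, new requests in it of size at most $D$, and a set of at most $g^{22}$ excluded primes such that the following hold.
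\begin{enumerate}
\item[(i)] The new thickness is at most $(2L+1)N$, and the maximum length grows by at most $n/g$. There are at most $k(\log n)^{CL}$ texts and new requests, where $C$ is absolute.
\item[(ii)] If $p$ is not excluded, every $p$-machine that meets the new requests has a modest refinement that meets the original ones.
\end{enumerate}
\end{theorem}

Theorem \ref{reduction} is proved in Section 8, using lemmas from Sections 6 and 7.

\begin{proof}[Proof of Theorem \ref{requests}]
The two words, active everywhere, form a library of thickness at most $2$, and the requests have size at most $g^L$. Apply Theorem \ref{reduction} $L$ times. Throughout, the thickness is at most $2(2L+1)^L\le(\log n)^L$, the lengths are at most $7n/4$, and $k\le5(\log n)^{CL^2}$. In particular, all implied constants are uniform over the $L$ applications.

At most $Lg^{22}$ primes are excluded, so some prime $p\le g^{23}$ is not. The final requests have size at most $1$, so they satisfy $b-a\le1$. None is a Phase request, and the others are met by the $2p$-state machine that stores $t\bmod p$ and the last letter. After $L$ modest refinements we obtain the required machine.
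\end{proof}

\section{Lemmas on words}

From now on the library, $D$ and $N$ are as in Theorem \ref{reduction}. We begin with some facts on periodic words. Their mirror images hold as well.

\begin{lemma}\label{periodic}
Let $u$ be primitive of length $\pi$.
\begin{enumerate}
\item[(a)] Some residue class modulo $\pi$ consists of $\pi$-stops of $u^\infty$. If a word contains a factor of $u^\infty$, then each place in this class that is preceded by $2\pi$ letters of the factor is a $\pi$-stop of the word.
\item[(b)] If $w$ is a factor of $u^\infty$ with $|w|\ge m\pi$, where $4\le m\le K$ is an integer, then $\|u\|\le4\|w\|/m$.
\item[(c)] Suppose $|w|\le 2n$, $w(e-1-2\pi,e-1]$ is a factor of $u^\infty$, $b\ge e$, and $[e,b)$ contains no $\pi$-stop of $w$. Then $w(e-1,b]$ consists of at most $L$ words with periods less than $3\pi/K$, followed by one letter, and has norm at most $14L\|u\|$. If also $e-1-K\pi/2\le a<e$, then $w(a,b]$ contains no $K$-power with a primitive root of length at least $\pi$.
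\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $u^\infty$ the function $\rho$ has period $\pi$. Suppose its maximum is $\pi'<\pi$. Factors of period $\pi'$ have bounded length by \eqref{fw}, so the proof of Lemma \ref{ancestors} gives a place with larger $\rho$, a contradiction. The second assertion follows from \eqref{fw}.

(b) Take a cheapest description of $w$. Suppose a piece, a factor of $v^\infty$, has length at least $2\pi$. Then $|v|\ge\pi$ by \eqref{fw}, so $u$ is a factor of $v^2$ and the piece costs at least $K\|u\|/2$. If there is no such piece, take every third one of $m-1$ consecutive copies of $u$ in $w$. These are at least $m/4$ copies, and they meet disjoint sets of pieces.

(c) We may assume $b>e$. Follow the ancestors of $b-1$ up to the first one, say $z_r$, that is less than $e$. This cuts $w(e-1,b-1]$ into $r\le L$ pieces with periods $\pi_0<\dots<\pi_{r-1}<\pi$. Let $W_i$ consist of the $(K-1)\pi_i$ letters ending at $z_{i+1}$. The factor from the start of $W_{r-1}$ to $e-1$ has period $\pi_{r-1}$, so by \eqref{fw} it is shorter than $2\pi$ and is a factor of $u^3$. In the same way, for $i<r-1$ the word $W_i$ is shorter than $2\pi_{i+1}$ and is a factor of $W_{i+1}$. Thus $\pi_i<3\pi/K$ and $\|W_i\|\le3\|u\|$ for all $i$. By (b), each piece has norm at most $12K\|u\|/(K-1)\le13\|u\|$.

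A $K$-power as in the last assertion would have at least $K/2$ periods in $w(e-1,b]$. By (a), this would put a $\pi$-stop in $[e,b)$.
\end{proof}

A \emph{pattern} is a set of at most $\log^2n$ constraints $(o,\epsilon)$, with offsets $o\ge1$ and letters $\epsilon$. It \emph{occurs} at $j$ in $x$ if $x_{j+o}=\epsilon$ for all its constraints. A \emph{window} at $j$ is an interval $(j,j+\lambda]$ carrying a pattern that occurs at $j$ and has offsets at most $\lambda$.

Put $T=(N+1)R$. A \emph{course} in a text $x$ is a sequence of places $a<t_0<\dots<t_T$ such that
\begin{itemize}
\item $x(a,t_T]$ has a plain start and norm at most $D$;
\item each $x(a,t_h]$ has a plain end;
\item each $(t_{h-1},t_h]$ contains a specified window.
\end{itemize}
A \emph{site} is a family of $\lceil g^{1/2}\rceil$ courses in one text whose intervals $[a,t_T]$ are disjoint. It has $g^{1/2+o(1)}$ windows in all.

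Sites are easy to find in periodic words. Let $u$ be primitive of length $\pi$, and fix a window of length $\lambda\ge\pi$ in $u^\infty$. Then
\begin{equation}\label{runsite}
\parbox{0.82\textwidth}{every factor of $u^\infty$ with length in $[g\lambda/2,K\pi)$ and norm at most $D$ contains, in its interior, a site whose windows are translates of the given one by multiples of $\pi$.}
\end{equation}
Indeed, we take $\pi$-starts of $u^\infty$ for the places $a$ and $\pi$-stops for the $t_h$, using $O(\lambda)$ letters per window.

We next set up the halving argument. Fix a text $x$ and an interval $J$ with $\|x(J)\|\le gD$, and let $\lambda_i=G^i$. A \emph{profile} is a sequence of patterns $P_1\sub\dots\sub P_L$, where $P_i$ has offsets at most $\lambda_i$. It determines words $v_i$ of length $\lambda_i$ as follows. Call a scale $i\ge2$ \emph{terminal} if $P_i=P_{i-1}$ and $v_{i-1}$ has a period at most $\lambda_{i-1}/2$. In that case $v_i$ continues $v_{i-1}$ with its least period. Otherwise $v_i$ is the letterwise majority of the words $x(j,j+\lambda_i]$ such that $[j,j+\lambda_i]\sub J$ and $P_i$ occurs at $j$. Ties are broken by a fixed rule under which $v_i$ satisfies $P_i$.

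Given an interval $I\sub J$, we classify each place $j\in I$. For $i=1,2,\dots$ in turn, we go through the following list, stopping as soon as a case applies.
\begin{enumerate}
\item If $j+\lambda_i>\max I$, then $j$ is \emph{unfinished}.
\item If $P_i$ does not occur at $j$, then $j$ is \emph{discarded}.
\item If $x(j,j+\lambda_i]\ne v_i$, then $j$ is \emph{deviant} at scale $i$.
\item If $i$ is terminal, then $j$ is \emph{periodic} at scale $i$.
\end{enumerate}
The process stops because $\lambda_L>2n$.

A place $j$ that is deviant at scale $i$ gives a \emph{child} of the profile. Choose an offset $o$ at which $x(j,j+\lambda_i]$ and $v_i$ differ, and replace each of $P_i,\dots,P_L$ by $P_i\cup\{(o,x_{j+o})\}$. We consider only the empty profile and its descendants.

\begin{lemma}\label{profiles}
The following hold.
\begin{enumerate}
\item[(a)] A sequence of successive children has length at most $(\log n+4)^L$, and no $P_i$ ever has more than $\log^2n$ constraints.
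\item[(b)] A place that is deviant or periodic in $I$ for a child is deviant in $I$ for its parent.
\item[(c)] If $j$ reaches scale $i$ and $j+\lambda_i\le\max I$, then every period of $x(j,j+\lambda_i]$ exceeds $\lambda_i/(2G^2)$. Any $\lambda_i$ consecutive places include at most $2G^2$ that reach scale $i$. In particular, at most $2LG^2$ places are unfinished.
\item[(d)] If the number of deviant places in $I$ lies in $[H/2,H]$, then $I$ contains a site each of whose windows carries the last pattern of some child.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) With $P_0=\emptyset$, passing to a child increases the vector $(|P_i\setminus P_{i-1}|)_{i\le L}$ lexicographically. While the lower scales stay fixed, every constraint added at scale $i$ after the first disagrees with a majority. It therefore at least halves the number of occurrences from which $v_i$ is computed, and that number stays positive. So each coordinate is at most $\log n+3$.

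(b) Say the child was formed at scale $i$. The two profiles agree below scale $i$, and no scale below $i$ is terminal. A place that is deviant for the child below scale $i$ is thus deviant for the parent. Any other place in question reaches scale $i$ and satisfies $P_i$ and the new constraint, so it is deviant for the parent at scale $i$.

(c) This is trivial for $i\le2$. If some place reaches a scale $i\ge3$, then $v_{i-1}$ begins with $v_{i-2}$ and $i-1$ is not terminal. We claim that $v_{i-1}$ has no period at most $\lambda_{i-2}/2=\lambda_i/(2G^2)$. Otherwise $v_{i-1}$ is the periodic continuation of $v_{i-2}$, and $P_{i-1}\ne P_{i-2}$. But the first constraint of $P_{i-1}\setminus P_{i-2}$ was added while $i-1$ was terminal, so it contradicts that continuation. This proves the claim. Since $v_{i-1}$ occurs at every place that reaches scale $i$, such places are more than $\lambda_i/(2G^2)$ apart, and (c) follows.

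(d) At least $H/(2L)$ places are deviant at a common scale $i$. By (c), we can choose $H/(4LG^2)\ge g(g+1)$ of them whose intervals $(j,j+\lambda_i]$ are disjoint. Make each interval a window by giving it the last pattern of the corresponding child.

No window lies in a factor of $x(I)$ that has a period $d$ and length at least $(K-2)d$. For otherwise $\lambda_i/d<2G^2$ by (c), and translation by multiples of $d$ gives at least $K-3-2G^2>H$ deviant places.

In a cheapest description of $x(I)$, a piece described as a factor of $v^\infty$ is longer than $(K-2)|v|$, since otherwise it is more cheaply described as a factor of $v^{K-1}$. So no piece contains a window. Form $g$ groups of $g$ consecutive windows, with a spare window between successive groups. The intervals spanned by the groups meet disjoint sets of pieces, so one of them has norm at most $D$.

Now take any $L$ consecutive windows, and apply Lemma \ref{ancestors} in $x(I)$ to the end of the last. None of the at most $L$ intervals $(z_{h+1},z_h]$ contains a window, so $z_r$ lies in the span of these windows. This span therefore contains a place at which no $K$-power of $x(I)$ ends. By symmetry it contains one at which none begins. We can thus build a site from left to right in the chosen group, skipping $O(L)$ windows for each one we use.
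\end{proof}

\section{Lemmas on machines}

Our first lemma lets a machine follow many simple procedures without forming their product.

A \emph{task} consists of a place $a$ in a text $x$, a set of states $U_0\ni s_x(a)$, and stages $1,\dots,r$. Stage $h$ has an advancing set $U_h$ and an aborting set of states. An \emph{attempt} can be launched at any visit of any text to $U_0$, and it begins in stage $1$. At each later place it dies if the state is in the aborting set of its stage. If not, it moves to the next stage when the state is in the advancing set. It \emph{finishes} on leaving stage $r$. The \emph{designated} attempt is the one launched at $a$ in $x$. We allow two kinds of task. In a \emph{restarting} task every aborting set contains $U_0$. In a \emph{relay} task the aborting set of stage $h$ contains $U_{h-1}$.

\begin{lemma}\label{schedule}
Given modestly many tasks for $M$, each with modestly many stages, there is a modest refinement of $M$ that follows some of their attempts, possibly dropping them early, and has these properties.
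\begin{enumerate}
\item[(a)] It holds at most one attempt of each task at a time. Its state shows which tasks have just been launched and which have just finished.
\item[(b)] It holds every designated attempt for as long as that attempt lasts.
\item[(c)] It stores the place modulo a prime $q$, and launches a task only at places congruent modulo $q$ to its designated place. We may require $q$ to divide none of modestly many given nonzero integers of absolute value at most $2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a given text and task, an attempt that is in stage $h$ at place $t$ has only one possible launch place. For a restarting task it is the last visit to $U_0$. For a relay task it is found by going back to the last visit to $U_{h-1}$, then to the preceding visit to $U_{h-2}$, and so on.

Call an attempt in any text \emph{punctual} if its launch place equals, as an integer, the designated place of its task. For each text and each designated place $a'$ of any task, consider the attempts that are alive at $a'-1$ or launched at $a'$. There are modestly many in all. Choose $q$ so that those among them that are launched in the residue class allowed by (c) are punctual.

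The \emph{list} of a set of attempts gives their tasks and current stages in order of launch, with ties broken in a fixed way, and with marks for attempts that have just been launched or just finished. Along one text, the list of punctual attempts changes modestly often. Let $\mathcal F$ consist of all these lists, over all texts, and the empty list. Then $|\mathcal F|$ is modest.

The refinement stores a member of $\mathcal F$. At each step it updates the attempts on the list. It then appends each task that is not on the list and can be launched under (c). Finally it deletes entries from the end until the list belongs to $\mathcal F$.

We claim that on every text the stored list is the list of punctual attempts, followed by some other attempts. By the choice of $q$, no other attempt is present when a punctual one is launched. Deletions never reach the punctual attempts, since their list belongs to $\mathcal F$. The claim follows by induction, and it gives (b).
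\end{proof}

The next lemma checks one letter at an exact offset, even when that letter is deep inside several runs.

\begin{lemma}\label{letter}
Let $\|x(a,b]\|\le D$ and $t\in(a,b]$. There are at most $L+1$ requests inside $[a,b]$, of size at most $D$, such that for every machine meeting them the following holds. There is a random DFA of modest size, whose alphabet is the set of states of the machine, that always accepts $s_x(a+1)\cdots s_x(b)$. It rejects with probability at least $1/2$ any word of length at most $2n$ that differs from this one in length or in letter $t-a$.
\end{lemma}

\begin{proof}
Let $t=z_0>\dots>z_r$ be the ancestors of $t$ in $x(a,b]$, viewed as places of $x$. Request Left on $[a,z_r]$. For $i<r$, request Phase on $[z_{i+1}-(K-1)\pi_i,z_i]$, with $y=x$ and $I=[z_i,t]$. Put $\alpha_i=s_x(z_i)$.

We define integers $F_0(Y),\dots,F_r(Y)$ for each word $Y$ of at most $2n$ states. Let $F_0(Y)=|Y|$ and $B_i=(2n+2)^{9^i}$. To define $F_{i+1}(Y)$, cut $Y$ after every occurrence of $\alpha_i$, obtaining $Y=Y_0\cdots Y_m$ with $Y_m$ possibly empty. Divide the sequence $F_i(Y_0),\dots,F_i(Y_m)$ into maximal constant blocks. Record nine numbers: $|Y|$, $m$, the values and lengths of the first three blocks, and the value of the fourth, with zeros for missing blocks. These are the digits of $F_{i+1}(Y)$ in base $B_i$. Thus $F_i(Y)<B_i$, and $F_i(Y)$ determines $|Y|$.

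\emph{Claim.} Let $1\le i\le r$ and $Y=s_x(z_i+1)\cdots s_x(t')$, where $t\le t'\le b$. If $F_i(Z)=F_i(Y)$, then letter $t-z_i$ of $Z$ is $\alpha_0$.

Cut $Y$ after each $\alpha_{i-1}$, and let $Y_{h-1}$ be the piece that ends at $z_{i-1}$. By the Phase request, the visits to $\alpha_{i-1}$ in $(z_i,z_{i-1}]$ are congruent modulo $\pi_{i-1}$, which is a period of the text there. The machine is deterministic, so $Y_1=\dots=Y_{h-1}$. The indices $0,\dots,h$ therefore lie in the first three blocks. Hence the pieces of $Z$ with these indices have the same values of $F_{i-1}$ as those of $Y$, and so the same lengths. In particular, letter $z_{i-1}-z_i$ of $Z$ is $\alpha_{i-1}$, which settles the case $i=1$. If $i>1$, the Phase request also shows that $Y_h$ extends at least to $t$, and we apply the claim inductively to $Y_h$ and $Z_h$.

For a prime $q$, we compute $F_{i+1}$ modulo $q$ as follows. Run the automaton for $F_i$ on the current piece, resetting it after each $\alpha_i$. Store the nine numbers modulo $q$ and the index of the current block, comparing values modulo $q$, and freeze the block data once the fourth block begins. The output is obtained by treating the current piece as complete. For $F_r$ this takes $q^{O(L)}$ states.

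Call $q$ \emph{bad} for a value of $F_{i+1}$ if it is bad for one of the at most four block values recorded in it, or divides the difference of two consecutive ones. No prime is bad for a value of $F_0$. By induction, a value of $F_i$ has at most $\log B_i$ bad primes, and the output is correct when $q$ is not bad for the true value.

The required DFA splits its input after the first $\alpha_r$, rejecting if there is none. It computes the length of the first part and $F_r$ of the second modulo $q$, and compares them with the values for $s_x(a+1)\cdots s_x(b)$. By the Left request, this word is split at $z_r$. By the claim (or trivially, if $r=0$), a word that should be rejected differs from it in one of the two integers. So at most $2\log B_L$ primes can cause that word to be accepted. Choose $q$ uniformly among the $\lceil4\log B_L\rceil$ smallest primes that are not bad for the intended value. Then $q^{O(L)}=\exp(O(L^2+L\log\log n))$ is modest.
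\end{proof}

We now turn sites into states that can be visited only after true occurrences of their patterns.

\begin{lemma}\label{tests}
Given modestly many sites, we can select a course from each, and $(\log n)^{O(L)}$ requests of size at most $D$ inside each selected course, with the following property. Every $p$-machine meeting these requests has a modest refinement $M_1$, which in turn has a modest refinement $M_2$, as follows. For each selected course, in a text $x$ say, there is an index $\beta$ such that every visit of a text $y$ to the state of $M_2$ at $t_{\beta+R}$ in $x$ is the last place of a sequence $j_0<\dots<j_R$ satisfying:
\begin{enumerate}
\item[(a)] for $h\ge1$, $j_h$ is the first place after $j_{h-1}$ at which $y$ visits the state of $M_1$ at $t_{\beta+h}$ in $x$;
\item[(b)] for at least $R/2$ values of $h$, the interval $(j_{h-1},j_h]$ is a translate of $(t_{\beta+h-1},t_{\beta+h}]$, and the pattern of its window occurs in $y$ at the translated place;
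\item[(c)] the intervals $(j_0,j_R]$ belonging to different visits of $y$ are disjoint.
\end{enumerate}
\end{lemma}

We call this state of $M_2$ the \emph{signal} of the site, and $t_{\beta+R}$ the \emph{signal place}. The sequences $j_0<\dots<j_R$ are \emph{tests}, and the stages $h$ in (b) are \emph{faithful}.

\begin{proof}
We first select courses whose intervals $[a,t_T]$ are disjoint as sets of integers, whatever their texts. Repeatedly take the earliest-ending available course of a site not yet served, and discard the courses that meet it. Each other site loses at most one course per step. There are fewer than $g^{1/2}$ sites, so all are served.

For each selected course, request Right on $[a,t_T]$ and Left on every $[a,t_h]$. Also make the requests of Lemma \ref{letter} for every interval $[t_{h-1},t_h]$ and every $t$ that is either $t_h$ or a position constrained by its window.

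For each $h$, consider the restarting task launched by $s_x(a)$ with a single stage, which advances on $s_x(t_h)$. Let $M_1$ be given by Lemma \ref{schedule} for all these tasks. The designated attempt finishes at $t_h$, and no other attempt of this task is held by $x$ in $(a,t_T]$. So the state $\gamma_h$ of $M_1$ at $t_h$ is visited by $x$ exactly once in $(a,t_T]$.

The texts have at most $N$ prefixes of length $t_T$. For each, note the largest $h$, if any, such that it visits $\gamma_h$ at $t_h$. Choose $\beta\in\{0,R,\dots,NR\}$ so that no noted index lies in $[\beta,\beta+R)$.

The machine $M_2$ adds to $M_1$ a counter modulo a prime $q$ and one workspace, shared by all sites. If the workspace is free, a check for a site begins at any visit to its $\gamma_\beta$ at a place congruent to $t_\beta$ modulo $q$. In stage $h$ the check feeds the states of $M_1$ to a DFA given by Lemma \ref{letter} for $[t_{\beta+h-1},t_{\beta+h}]$. The stage ends at the next visit to any of $\gamma_0,\dots,\gamma_T$. If this is a visit to $\gamma_{\beta+h}$ and the DFA accepts, the stage is passed. Otherwise the workspace is freed. When stage $R$ is passed, the workspace is freed and the state records, for one step, the success of this site. This is a modest refinement.

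Choose $q$ so that the places $t_\beta$ of different sites are distinct modulo $q$, and so that the following holds for every two sites, possibly equal, with primes marking the data of the second: the last visit of $x$ to $\gamma'_{\beta'}$ before $t_\beta$ is congruent to $t'_{\beta'}$ only if it equals $t'_{\beta'}$.

We claim that the workspace is free when $x$ reaches $t_\beta$. A check occupying it must have begun at the last visit to its own $\gamma'_{\beta'}$, and hence exactly at $t'_{\beta'}$. It thus belongs to a course lying entirely before ours. By the choice of $\beta'$, the text $x$ visits $\gamma'_h$ at $t'_h$ for some $h\ge\beta'+R$. That visit ends the check if it is still running, which proves the claim. So the intended check begins, and it succeeds at $t_{\beta+R}$. Every visit to the signal is therefore the end of a successful check, which gives (a) and (c).

It remains to choose the DFAs. Independently for each stage, pick uniformly one of the at most $\log^2n+1$ positions $t$ above, and then a random DFA from Lemma \ref{letter}. For a fixed text, site and $j_0$, the places in (a) do not depend on these choices. Since a state determines the last letter read, each unfaithful stage fails with probability at least $1/(2\log^2n+2)$. So a sequence with more than $R/2$ unfaithful stages succeeds with probability $\exp(-\Omega(\log^2n))$. There are at most $n^2$ choices of text, site and $j_0$, and a union bound gives (b).
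\end{proof}

We record three consequences. First, the translation in a faithful stage is by a multiple of $p$. Second, a faithful stage ends in the same state of $M_1$ as the intended stage. From there, $M_1$ passes through the same states for as long as it reads the same letters, and by (a) these states determine where the test ends.

Third, consider a restarting task with a stage that advances on the signal, and suppose its designated attempt finishes. After Lemma \ref{schedule} is applied, every visit to the state at that finishing place is the end of a held attempt. Assign to the visit the test that advanced this attempt. Held attempts of the task do not overlap, and neither do tests. Hence
\begin{equation}\label{backed}
\parbox{0.82\textwidth}{in any interval of a text, all but at most two visits to this state have distinct assigned tests lying inside the interval.}
\end{equation}
The same is true of the signal itself.

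\section{Proof of Theorem \ref{reduction}}

We will specify sites, switches, further requests and excluded primes, none of which depends on $p$ or on a machine. The new requests are those we name explicitly, those of the switches, and those that Lemma \ref{tests} attaches to the sites. All sites lie in the original library.

Given a $p$-machine meeting the new requests, we refine it in the following order. We first filter it so that Lemma \ref{switch} applies to every switch, and call the result $M$. Next, Lemma \ref{tests} gives $M_1$ and $M_2$. We then apply Lemma \ref{schedule} once to all the tasks of Steps 1, 4 and 5, and filter, obtaining $M_3$. Steps 2 and 7 add a bounded number of further modest refinements. Unless we say otherwise, $s_x$ refers to $M$.

\step{Step 1: Phase requests.} We treat the given Phase requests together with those to be added in Step 2. Let $u$ consist of the last $\pi$ letters of $x(a,b]$. By Lemma \ref{periodic}(b), $\|u\|\le4gD/K$.

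The $\pi$ rotations of $u$ are distinct. As long as two or more remain, choose an offset at which they do not all agree, and keep those with a least frequent letter there. This gives at most $\log\pi$ constraints satisfied by exactly one rotation $\tilde u$. For each period $\pi'<\pi$ of the at most $L+1$ words making up $y(I)$, add two constraints describing unequal letters at distance $\pi'$ in $\tilde u^2$. These exist by \eqref{fw}. We obtain a window of length $2\pi$ whose pattern occurs in $u^\infty$ in just one residue class modulo $\pi$, and in none of those words.

Choose a $\pi$-start $a'$ with $2g\pi\le b-a'\le3g\pi$. The word $x(a',b]$ has a plain start, a plain end and norm at most $D$. Request Left and Right on $[a',b]$, and use \eqref{runsite} to put a site in its interior. Consider the restarting task launched by $s_x(a')$ that advances first on the signal and then on $s_x(b)$. Its designated attempt finishes at $b$. Let $\alpha$ be the resulting state at $b$.

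A test inside $I$ would contain $R/2>L$ disjoint translated windows in which the pattern occurs. One of them would lie within one of the words making up $y(I)$, which is impossible. By \eqref{backed}, $y$ visits $\alpha$ at most twice in $I$.

Now suppose $x$ visits $\alpha$ at $j\in[a,b]$, with its test inside $[a,b]$. A faithful stage is translated by a multiple of $\pi$. From the ends of this stage and of the intended one, $M_1$ passes through the same states as long as both places stay in $[a,b]$. In both cases it completes the test and then reaches $s_x(b)$ within $[a,b]$, so it does so after the same number of letters. Thus $j\equiv b\pmod\pi$. At most four unwanted visits remain, and we filter them out. So $M_3$ meets the request.

\step{Step 2: Split requests.} If $b=e$, every $p$-machine meets the request. Otherwise, compute $\rho$ in the words $x(a,b]$ and $y(a,b]$, keeping the original numbering of places. Let $\pi$ be its largest value on $[e,b)$ in either word, and let $z$ be the first place of $[e,b)$ where $\pi$ is attained, say in $x$.

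If $\rho(t)=\pi$ for some $t\in[e,b)$ in either word, then the next ancestor of $t$ has larger $\rho$, and so lies before $e$. That word then has period $\pi$ on $(e-1-(K-1)\pi,t]$. This cannot hold for both words, because $x_e\ne y_e$. So $\rho<\pi$ on all of $[e,b)$ in $y$, and in particular $\pi\ge2$. Let $u=x(z-\pi,z]$, so that $\|u\|\le4gD/K$.

By Lemma \ref{periodic}(c), we may add a Phase request on $[z-K\pi,z]$ in $x$, with $I=[e-1,b]$ in $y$. It is handled by Step 1. We also make a new Split request on $[e-1-2\pi,z]$. This is a valid request, since by \eqref{fw} a $K$-power with root shorter than $\pi$ that ends in $[e,z)$ begins after $e-1-2\pi$. Its size is at most $(14L+3)\|u\|\le D$ by Lemma \ref{periodic}(c).

Together, these two requests show that $y$ never visits in $[e,b]$ the state of $M_3$ at $z$ in $x$. So $x$ and $y$ visit this state different numbers of times in $[1,b]$. Form the vector of differences of visit counts, over all states, for each of the at most $k$ Split requests. For a suitable modest prime $q>k$, all these vectors are nonzero modulo $q$. A random linear form modulo $q$ vanishes on each with probability $1/q$, so some form vanishes on none. Adjoining one counter that evaluates this form on the visit counts meets all the Split requests.

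\step{Step 3: Rounds.} Fix a Left or Right request on $J=[a,b]$ in $x$, and use profiles for this $J$. We construct a sequence of rounds. Each round has at most $g$ profiles and imposes a condition on intervals $I\sub J$. There are three types.
\begin{itemize}
\item An \emph{ordinary} round requires each of its profiles to have at most $H$ deviant and at most $2K$ periodic places in $I$.
\item An \emph{entry} round has one profile and a distinguished run. It allows at most $H$ deviant places, and at most one periodic place that does not belong to this run.
\item An \emph{exit} round has one profile and a distinguished run. It allows at most $H$ deviant places.
\end{itemize}
Here a place $j$ that is periodic at scale $i$ \emph{belongs} to the run that extends $x(j,j+\lambda_i]$. For a given profile all these runs have the same period $\pi$, and periodic places belonging to one run are congruent modulo $\pi$.

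Round $0$ is ordinary and has only the empty profile. It begins with the interval $\{b\}$ for a Left request and $\{a\}$ for a Right request. Round $\nu$ extends the current interval one place at a time, for as long as its condition holds, and arrives at an interval $I_\nu$. If $I_\nu=J$ we stop. Otherwise we choose the next round as follows. Note that a one-place extension adds at most $L$ deviant places and at most one periodic place for each profile.

If some profile has at least $H/2$ deviant places in $I_\nu$, apply Lemma \ref{profiles}(d). The next round is ordinary. It has the resulting site, and its profiles are the children used by that site. By Lemma \ref{profiles}(b), its condition holds on $I_\nu$.

Otherwise some profile has reached its limit on periodic places, and the next round keeps just this profile. Call a run \emph{completed} if a periodic place of $I_\nu$ belongs to it, it ends at a place $e-1$, and $[e,\max I_\nu]$ contains a $\pi$-stop. If there is a completed run, the next round is an exit round for it.

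For a Left request there always is one. Indeed, $x(J)$ has a plain end, so fewer than $K$ of the $2K$ periodic places belong to a run that reaches $b$. Moreover $b$ is a $\pi$-stop, because a $K$-power with a shorter root ending at $b$ cannot lie in $x(J)$ and, by \eqref{fw}, cannot contain it.

For a Right request there is one whenever periodic places $j<j'$ belong to different runs. The first run then ends before $j'+\pi$, and Lemma \ref{periodic}(a) gives a $\pi$-stop in $(j'+2\pi,j'+3\pi]$. This covers the case that round $\nu$ is an entry round.

The only remaining case is that of a Right request in which all $2K$ periodic places belong to one run. Since $x(J)$ has a plain start, this run begins at a place $\sigma>a$. The next round is an entry round for it.

In each case the new condition holds on $I_\nu$. At least every third round passes to children, so there are $(\log n)^{O(L)}$ rounds by Lemma \ref{profiles}(a). We give each round $\nu\ge1$ a place $w_\nu\in I_{\nu-1}$, and let $w_0$ be the place at which round $0$ began. For an ordinary round, $w_\nu$ is the signal place of its site. The next two steps define $w_\nu$ for the other types.

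In both steps, $i$ is the scale of the periodic places, $\lambda=\lambda_{i-1}$, and $u$ is the prefix of $v_i$ of length $\pi$. By Lemma \ref{profiles}(c), we have $\lambda/(2G)<\pi\le\lambda/2$, and so $2g\lambda\le K\pi/2$. Applying Lemma \ref{periodic}(b) to $v_i$ gives $\|u\|\le8D\pi/(g^2\lambda)$. Consequently
\begin{equation}\label{small}
14L\|u\|\le D/2,\quad\text{and}\quad\|w\|\le D/2\ \text{ for factors $w$ of $u^\infty$ with $|w|\le2g\lambda$.}
\end{equation}
The site of the round will come from \eqref{runsite}. Its windows have length $\lambda$, carry $P_{i-1}=P_i$, and lie in the distinguished run at places congruent modulo $\pi$ to its periodic places.

\step{Step 4: Exit rounds.} Let the run end at $e-1$, and let $b'$ be the first $\pi$-stop with $b'\ge e$. Let $a'$ be a $\pi$-start among the first $\pi$ places of $[e-1-g\lambda,e-1]$. Then $[a',b']\sub I_{\nu-1}$. By Lemma \ref{periodic}(c) and \eqref{small}, the word $x(a',b']$ has a plain start, a plain end and norm at most $D$. Request Right on $[a',b']$, and put the site inside $[a',e-1]$.

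Add a text $x^*$, obtained from $x(0,e-1]$ by continuing the run up to place $e+\pi$. Its active interval is $[e-1-g\lambda,e+\pi]$. By Lemma \ref{periodic}(a), $(x,x^*,a')$ is a switch. It has $b_x\le b'$, and its requests have size at most $D$. Let $E$ and $\omega$ be as in Lemma \ref{switch}.

Take the restarting task launched by $s_x(a')$ whose first stage advances on the signal, and whose second stage advances on $\omega$ and is also aborted by $E\setminus\{\omega\}$. Its designated attempt finishes at a place in $[e,b']$, which we take as $w_\nu$.

We claim that a test assigned to a finishing attempt in $x$ has no faithful stage whose translated window is at a periodic place $j$. Suppose it does. The text after $j$ begins with $v_i$. The part of $x^*$ after the start of the intended window is a prefix of $v_i$, because it is shorter than $G\lambda$. So from the end of the faithful stage, $M_1$ repeats its behaviour on $x^*$ up to the end of $x^*$. The test ends at the translate of the signal place, and the next visit to $E$ is not to $\omega$. The attempt therefore dies, which proves the claim.

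\step{Step 5: Entry rounds.} Let the run begin at $\sigma>a$. Let $a'$ be the last $\pi$-start before $\sigma$, and put $b'=\sigma+g\lambda$. We have $a'\ge a$, since $a$ is a $\pi$-start by the mirror image of the argument for $b$ in Step 3. Thus $[a',b']\sub I_{\nu-1}$. By \eqref{small} and the mirror image of Lemma \ref{periodic}(c), the word $x(a',b']$ has norm at most $D$ and contains no $K$-power with a primitive root of length at least $\pi$. So it has a plain start, and $x(a',t]$ has a plain end for every $\pi$-stop $t\in(a',b']$. Put the site inside $[\sigma+3\pi,b']$. Request Right on $[a',b']$, and Left on $[a',t_h]$ for every $t_h$ of the selected course.

Continue $x(0,a']$ by the periodic word that agrees with the run, extended backwards to $a'$. The result first differs from $x$ in some letter $e\le\sigma$. By \eqref{fw} and the decomposition of $x(a',\sigma]$ from Lemma \ref{periodic}(c), we have $e-a'\le2(L+1)\pi$. Cut this word at $e+\pi$ and add it as a text $x^\circ$, with active interval $[a',e+\pi]$. By Lemma \ref{periodic}(a), $(x,x^\circ,a')$ is a switch with $b_x\le\sigma+3\pi$. Its requests have size at most $D$.

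With $E$ and $\omega$ from this switch, take the restarting task launched by $s_x(a')$ whose first stage advances on $\omega$ and is also aborted by $E\setminus\{\omega\}$, and whose second stage advances on the signal. By the Left requests, the designated attempt finishes exactly at the signal place, which we take as $w_\nu$. Put $\delta=w_\nu-a'$.

Let $V$ be the set of places in the run, congruent to $w_\nu$ modulo $\pi$, at which $x$ visits the signal. We claim that, for a suitable $q$ in Lemma \ref{schedule}, the resulting state at $w_\nu$ is visited at most twice in $V$. We may assume $|V|\ge2$. Let $\Pi$ be the difference of its first two elements. The state of $M_2$ has period $\Pi$ from $\min V$ to the end of the run, and $V$ is a progression with difference $\Pi$.

If $s_x(a')$ is not visited in this periodic part, then at most one held attempt finishes there after $\min V$, and the claim holds. Otherwise there is a $\delta'\le\Pi$ such that any attempt finishing at $j\in V\setminus\{\min V\}$ was launched at $j-\delta'$. If $\delta'=\delta$, the attempt begins in the run at a place congruent to $a'$ modulo $\pi$. It then reads $x^\circ(a',e+\pi]$ and dies in its first stage. If $\delta'\ne\delta$, we require $q\nmid\delta-\delta'$, and Lemma \ref{schedule}(c) rules out the visit. This proves the claim.

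\step{Step 6: Excluding primes.} For a profile of round $\nu$, call a place of $I_\nu$ \emph{counted} if it is deviant, unfinished, or one of the periodic places whose number the round limits. There are at most $H+2LG^2+2K\le3K$ counted places. Exclude every prime that divides the difference of two counted places of the same profile and round. Over all requests, this excludes at most $g^{1+o(1)}K^2\le g^{22}$ primes.

Suppose $p$ is not excluded. We show that, before the filtering that produces $M_3$, the state at $w_\nu$ is visited by $x$ at most $R+4$ times in $I_\nu$. In round $0$ every place is counted, so there is only one visit.

For $\nu\ge1$, by \eqref{backed} it suffices to show that at most $R+2$ visits have their tests inside $I_\nu$. Choose a faithful stage $h$ in each such test, and let $j$ be the place of its translated window. Then $j$ is not discarded for the profile attached to that window, and $j\bmod p$ is determined by $h$. So for each $h$, at most one test has $j$ counted. This accounts for at most $R$ visits.

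If $j$ is not counted, it is periodic and the round is not ordinary. Step 4 shows that the round is not an exit round. In an entry round, $j$ belongs to the distinguished run, so the translation is by a multiple of $\pi$. The text after $j$ begins with $v_i$, so the test ends at the translate of the signal place, which lies in $V$. By Step 5, this accounts for at most two more visits.

After filtering, we conclude that
\begin{equation}\label{unique}
\text{the state of $M_3$ at $w_\nu$ is visited by $x$ exactly once in $I_\nu$.}
\end{equation}

\step{Step 7: Left and Right requests.} In this step $s_x$ refers to $M_3$. Consider a Left request, and start with the place $w_\nu$ of the last round. While $w_\nu<b$, pass to $w_\mu$, where $\mu<\nu$ is largest with $w_\mu>w_\nu$. Then $w_{\mu+1}\le w_\nu$ and $w_{\mu+1}\in I_\mu$, so $[w_\nu,w_\mu]\sub I_\mu\sub I_\nu$. We obtain places $c_0<\dots<c_r=b$. By \eqref{unique}, each of $s_x(c_{h-1})$ and $s_x(c_h)$ is visited only once in $[c_{h-1},c_h]$, and $s_x(c_0)$ is visited only once in $J$.

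If $r=0$ the request is already met. Otherwise take the relay task with $U_h=\{s_x(c_h)\}$, in which stage $h$ is aborted only by $U_{h-1}$. Its designated attempt is launched at $c_0$ and finishes at $b$. Any other held attempt that finishes in $(a,b)$ was launched before $a$, so there is at most one. Lemma \ref{schedule}, followed by filtering, therefore meets the request.

For a Right request, the mirror image of this selection gives $a=c_0<\dots<c_r$ with the same property for consecutive places, and with $s_x(c_r)$ visited only once in $J$. Take the corresponding relay task, and add a last stage that never advances and is aborted by $s_x(c_r)$. The designated attempt is held throughout $[a,b]$. So the state that records its launch is not visited in $(a,b]$.

One application of Lemma \ref{schedule} and one filtering serve all Left and Right requests at once. This proves (ii).

\step{Step 8: The new library.} Each original request produces $(\log n)^{O(L)}$ sites and new texts, and each site produces $(\log n)^{O(L)}$ new requests. These bounds do not involve $k$. Every new request in an old text lies within the interval of the request that produced it, and every request in a new text lies in its active interval. A new text is at most $\pi\le n/g$ letters longer than the text it came from.

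It remains to bound the thickness. A text $x^*$ or $x^\circ$, with its active interval, is determined by $x$, the scale $i$ and the run. We add each only once. Fix $x$ and $i$, and put $\lambda=\lambda_{i-1}$. The runs in question have length at least $G\lambda$ and periods in $(\lambda/(2G),\lambda/2]$, so any two share fewer than $\lambda$ letters.

Their ends are therefore at least $(G-1)\lambda$ apart, and the texts $x^*$ have disjoint active intervals. If one of them is active at $t$, then $x$ is active at $t-\lambda$.

For the texts $x^\circ$, take two runs beginning at $\sigma_1<\sigma_2$, with periods $\pi_1$ and $\pi_2$. The first active interval ends by $\sigma_1+\pi_1$. Let the second begin at $a'$. By the mirror image of Lemma \ref{periodic}(c), $x(a',\sigma_2]$ consists of a letter and at most $L$ words with periods less than $3\pi_2/K<\pi_1$. By \eqref{fw}, it shares at most $L\lambda+1$ letters with the first run. Since $\sigma_2\ge\sigma_1+(G-1)\lambda$, this forces $a'>\sigma_1+\pi_1$. So these active intervals are disjoint too, and they lie within the active interval of $x$.

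Summing over the two kinds of new text and the at most $L$ scales, at most $2LN$ new texts are active at any place. A new text agrees with an old one up to the start of its active interval, so a new prefix of length $t$ must come from a text active at $t$. The thickness is thus at most $(2L+1)N$. This proves (i) and completes the proof of Theorem \ref{reduction}. \qed

\section{Limits of the method}

The exponent $3/4$ comes from balancing two costs. The counter modulo $p$ needs $n^{O(1/L)}$ states. Each level multiplies the number of requests by $(\log n)^{O(L)}$, so there may be $(\log n)^{O(L^2)}$ of them, and each of the $L$ levels costs a fixed power of that number. We have no reason to think that $3/4$ is the true exponent. However, even a constant cost per level would leave this balance at $\exp(O(\sqrt{\log n}))$. Whether $f(n)$ is bounded by a power of $\log n$ remains open.

\end{document}
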